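\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Nr}{\mathcal{N}}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\Mx}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\aleq}{\lesssim}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\di}{div}

\title[Harmonic maps of small mean oscillation]{Regularity of weakly harmonic maps of small mean oscillation into arbitrary closed manifolds}
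\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a weakly harmonic map $u\in W^{1,2}(B^n,\Nr)$ into an arbitrary closed manifold is smooth as soon as its BMO-seminorm is small. The dimension $n$ is arbitrary, and neither stationarity nor a Morrey bound on $\nabla u$ is assumed. Thus a weakly harmonic map is smooth if and only if it is locally in VMO.

More generally, the gradient of any $W^{1,2}$-map with small BMO-seminorm is controlled pointwise by the Riesz potential of its tension field. This yields a Calder\'on--Zygmund theory for the tension field, as well as regularity and uniqueness of weak solutions to the harmonic map heat flow that are small in BMO. No gauge is used. The main tool is a monotonicity formula for a modified $L^1$-norm of the tension field along the heat flow. We also show that the regularity theorem fails for general systems with antisymmetric potentials.
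\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\Nr\subset\R^N$ be a smooth closed submanifold and let $B\subset\R^n$, $n\geq2$, be a ball. A map $u\in W^{1,2}(B,\Nr)$ is weakly harmonic if its tension field
\[
\tau(u):=\Delta u+A(u)(\nabla u,\nabla u)
\]
vanishes as a distribution. Up to sign, $A$ is the second fundamental form of $\Nr$.

The quadratic term is only in $L^1$, so regularity depends on its finer structure. For $n=2$ all weakly harmonic maps are smooth by H\'elein's theorem \cite{H91}. For $n\geq3$ Rivi\`ere \cite{R95} constructed weakly harmonic maps that are nowhere continuous, and one looks for the weakest condition that excludes singularities.

For the round sphere this condition is known. There the quadratic term is a div-curl product, and by \cite{CLMS} and the duality of Hardy space and BMO it is enough that
\begin{equation}\label{eq:bmo}
[u]_{BMO(B)}:=\sup_{B(x,r)\subset B}\ \fint_{B(x,r)}|u-(u)_{B(x,r)}|\quad\text{is small}.
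\end{equation}
This mechanism is behind Evans' partial regularity theorem \cite{E91}. See also \cite{CWY99,M03}, and \cite{S03} for $p$-harmonic maps. Every continuous map satisfies \eqref{eq:bmo} on small balls, so the condition is also necessary.

For a general target, Bethuel's argument \cite{B93} gives regularity if
\begin{equation}\label{eq:morrey}
\sup_{B(x,r)\subset B}\ r^{2-n}\int_{B(x,r)}|\nabla u|^2\quad\text{is small}.
\end{equation}
For stationary maps of small energy, \eqref{eq:morrey} is supplied in the interior by the monotonicity formula. Rivi\`ere \cite{R07} discovered that the equation has the form
\begin{equation}\label{eq:antisym}
-\Delta u^i=\Omega_{ij}\cdot\nabla u^j,\qquad \Omega_{ij}=-\Omega_{ji},\qquad |\Omega|\leq C|\nabla u|,
\end{equation}
and Rivi\`ere--Struwe \cite{RS08} derived Bethuel's theorem from \eqref{eq:antisym}. In both proofs \eqref{eq:morrey} is what controls the Coulomb gauge. It implies \eqref{eq:bmo} by the Poincar\'e inequality, whereas \eqref{eq:bmo} by itself says nothing about the size of $\nabla u$. Rivi\`ere--Strzelecki \cite{RSt05} obtained regularity under \eqref{eq:bmo}, but for solutions which are assumed to have second derivatives in $L^p$, $p>1$.

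A similar gap between spheres and general targets appears for the $n$-Laplacian. Martino--Schikorra \cite{MS23} combined the Coulomb gauge with the potential theory of Kuusi--Mingione \cite{KM18}, and proved that $n$-harmonic maps are continuous if $\nabla u\in L^{(n,2)}$. Potential theory turns an $L^1$ right-hand side into a weak-type gradient bound, and the extra assumption is the price for treating the rotated nonlinearity as such a right-hand side. For general antisymmetric potentials it cannot be avoided \cite{MS26,Sch26}. This suggests looking for a potential theory of the tension field itself, in which the geometric nonlinearity is not counted as part of the data. We do so for the Dirichlet energy.

\begin{question}
Does \eqref{eq:bmo} imply regularity of weakly harmonic maps into every closed manifold? More generally, under \eqref{eq:bmo}, does $\tau(u)$ control $u$ as well as $\Delta u$ does for $\R^N$-valued maps?
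\end{question}

The answer to both parts is yes. In the following statements $\eps_0>0$ and $C$ depend only on $n$ and $\Nr$.

\begin{theorem}\label{th:main}
Let $B=B(x_0,r)\subset\R^n$, and let $u\in W^{1,2}(B,\Nr)$ be weakly harmonic with $[u]_{BMO(B)}\leq\eps_0$. Then $u$ is smooth in $B$, and
\[
\sup_{B(x_0,r/2)}|\nabla u|\leq \frac Cr\,[u]_{BMO(B)}.
\]
In particular, a weakly harmonic map is smooth near a point $x$ if and only if $[u]_{BMO(B(x,r))}\to0$ as $r\to0$.
\end{theorem}

Theorem~\ref{th:main} contains the theorems of H\'elein and Bethuel for smooth targets and Euclidean domains. In contrast to these, it is not a consequence of the structure \eqref{eq:antisym}.

\begin{theorem}\label{th:example}
Let $n\geq3$. There is a constant $C=C(n)$ such that for all sufficiently small $\eps>0$ there is a discontinuous solution $u\in W^{1,2}_{loc}\cap L^\infty(\R^n,\R^5)$ of \eqref{eq:antisym} with $[u]_{BMO(\R^n)}\leq C\eps$.
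\end{theorem}

We deduce Theorem~\ref{th:main} from pointwise estimates that hold for arbitrary maps. For a measure $\mu$ on $B$ we set $\Mx\mu(x):=\sup_{s>0}s^{-n}|\mu|(B(x,s)\cap B)$.

\begin{theorem}\label{th:potential}
Let $B=B(x_0,r)$ and $u\in W^{1,2}(B,\Nr)$ with $[u]_{BMO(B)}\leq\eps_0$. Assume that $\tau(u)=\mu$ is a finite $\R^N$-valued measure. Then for almost every $x\in B(x_0,r/2)$,
\begin{align}
|\nabla u(x)|&\leq C\int_B\frac{d|\mu|(y)}{|x-y|^{n-1}}+C\fint_B|\nabla u|,\label{eq:riesz}\\
|\nabla u(x)|^2&\leq C\,[u]_{BMO(B)}\Big(\Mx\mu(x)+\frac1r\fint_B|\nabla u|\Big).\label{eq:maximal}
\end{align}
\end{theorem}

Inequality \eqref{eq:riesz} has the form of the gradient estimate in \cite{KM18}. Its right-hand side is linear in $\mu$, and the energy of $u$ does not appear in it. The usual mapping properties of the Laplacian now carry over to $\tau$.

\begin{corollary}\label{co:CZ}
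Let $u$ be as in Theorem~\ref{th:potential}, with $B=B(0,1)$.
\begin{enumerate}
\item $\|\nabla u\|_{L^{(\frac n{n-1},\infty)}(B(0,1/2))}\leq C\big(|\tau(u)|(B)+\|\nabla u\|_{L^1(B)}\big)$.
\item If $\tau(u)\in L^q(B)$ for some $q\in(1,\infty)$, then $u\in W^{2,q}_{loc}(B)$ and
\[
\|\nabla^2u\|_{L^q(B(0,1/4))}+\|\nabla u\|^2_{L^{2q}(B(0,1/4))}\leq C_q\big(\|\tau(u)\|_{L^q(B)}+\|\nabla u\|_{L^1(B)}\big).
\]
\item If $\tau(u)\in L^{(n,1)}(B)$, then $u\in C^1(B)$.
\end{enumerate}
\end{corollary}

Estimates of type (2) were obtained for $n=2$ by Sharp--Topping \cite{ST13}, and in higher dimensions under Morrey smallness by Moser \cite{M15} and Sharp \cite{Sh14}.

Theorem~\ref{th:potential} also applies to the time slices of the harmonic map heat flow
\begin{equation}\label{eq:flow}
\partial_tu=\Delta u+A(u)(\nabla u,\nabla u).
\end{equation}
By a weak solution we mean an $\Nr$-valued distributional solution such that $\nabla u$ and $\partial_tu$ are square integrable in space-time. No energy inequality or monotonicity formula is required.

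\begin{theorem}\label{th:flow}
\begin{enumerate}
\item Let $u$ be a weak solution of \eqref{eq:flow} in $B\times(0,T)$ with $[u(t)]_{BMO(B)}\leq\eps_0$ for a.e.\ $t$. Then $u$ is smooth in $B\times(0,T)$.
\item Let $M$ be $\R^n$ or a flat torus, and let $r_0>0$. For given initial data there is at most one weak solution in $M\times(0,T)$ such that $[u(t)]_{BMO(B(x,r_0))}\leq\eps_0$ for a.e.\ $t$ and all $x$.
\end{enumerate}
\end{theorem}

Weak solutions are not unique in general \cite{C90}. Earlier regularity and uniqueness criteria, such as those of Freire \cite{F95}, Wang \cite{W08} and Huang--Wang \cite{HW16}, involve scale-invariant norms of the gradient. For initial data that are small in BMO, a smooth solution was constructed by Wang \cite{W11}; see also Koch--Lamm \cite{KL12}.

This smooth solution is also the starting point of our proof. We extend $u$ to a periodic map and let it flow. The use of the heat flow as a geometric mollifier is familiar from Tao's caloric gauge \cite{T04}. In this way Theorem~\ref{th:potential} reduces to the following statement.

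\begin{theorem}\label{th:periodic}
There is $\eps_2=\eps_2(n,\Nr)>0$ such that the following holds. Let $u\in W^{1,2}_{loc}(\R^n,\Nr)$ be periodic with $[u]_{BMO(\R^n)}\leq\eps_2$, and assume that $\tau(u)=\mu$ is a locally finite measure. Let $U$ be the solution of \eqref{eq:flow} with initial data $u$ given by Proposition~\ref{pr:existence}. Then for all $x\in\R^n$ and $t>0$,
\[
|\partial_tU(x,t)|+\sqrt t\,|\nabla\partial_tU(x,t)|\leq C\,t^{-\frac n2}\int_{\R^n}e^{-|x-y|/\sqrt t}\,d|\mu|(y).
\]
\end{theorem}

If $\mu=0$, the flow does not move, and hence $u=U(t)$ is smooth.

Let us explain the difficulty. Write $V=\partial_tU=\tau(U)$, and fix $K\geq1$ such that the curvature tensor of $\Nr$ satisfies $|\Rm(X,Y)Z|\leq K|X||Y||Z|$. The classical computation, cf.\ \cite{ES64,Ha67}, gives $(\partial_t-\Delta)|V|\leq K|\nabla U|^2|V|$. Since $|\nabla U|^2\leq C\eps^2/t$ with $\eps=[u]_{BMO}$, we get
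\[
\|V(t)\|_{L^1}\leq (t/s)^{C\eps^2}\|V(s)\|_{L^1}.
\]
For a weakly harmonic map one can show that $\|V(s)\|_{L^1}\to0$ as $s\to0$, but without a rate. So no power of $t/s$ may be lost, however small. We avoid the loss by replacing $|V|$ with
\begin{equation}\label{eq:density}
|V|-2Kt\sum_{k=1}^n\frac{|V\wedge\partial_kU|^2}{|V|}.
\end{equation}
The integral of \eqref{eq:density} turns out to be nonincreasing in $t$. This is the main new ingredient, and it gives the following estimate on a flat torus $\T^n$.

\begin{proposition}\label{pr:L1intro}
Let $U:\T^n\times(0,T]\to\Nr$ be a smooth solution of \eqref{eq:flow} with
\begin{equation}\label{eq:kappa}
t|\nabla U|^2\leq\kappa,\qquad t|\partial_tU|\leq\kappa,\qquad\text{where }\kappa:=\frac1{22K}.
\end{equation}
Then
\[
\|\partial_tU(t)\|_{L^1(\T^n)}\leq\tfrac{11}{10}\,\|\partial_tU(s)\|_{L^1(\T^n)}\qquad\text{for all }0<s<t\leq T.
\]
\end{proposition}

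We point out the limits of these results. The domain is flat and the target is smooth. Moreover, we only treat the Dirichlet energy. The computation behind Proposition~\ref{pr:L1intro} needs a linearized operator with scalar principal part, which the vectorial $p$-Laplacian does not have for $p\neq2$. In particular, the Lorentz assumption of \cite{MS23} for $n$-harmonic maps is not removed here.

\subsection*{Outline of the paper:}
Section~\ref{s:prelim} collects parabolic estimates and constructs the flow. In Section~\ref{s:extension} we localize by reflection and deduce Theorem~\ref{th:potential} from Theorem~\ref{th:periodic}. Section~\ref{s:L1} contains the monotonicity formula and a weighted version of Proposition~\ref{pr:L1intro}. In Section~\ref{s:initial} we study the flow as $t\to0$ and prove Theorem~\ref{th:periodic}. The applications to harmonic maps and to the heat flow are in Sections~\ref{s:harmonic} and~\ref{s:flow}. The counterexample is built in Section~\ref{s:example}.

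\subsection*{Notation:}
We write $a\aleq b$ if $a\leq Cb$ with $C$ depending only on $n$ and $\Nr$. Repeated indices are summed. The mean value of $u$ over $E$ is $(u)_E$, and $L^{(p,q)}$ denotes the Lorentz spaces. Parabolic cylinders are $P_r(x,t):=B(x,r)\times(t-r^2,t]$. A map on $\R^n$ is called periodic if it is defined on $\T^n=\R^n/L\mathbb Z^n$ for some $L>0$. Constants never depend on $L$.

\section{Preliminaries and heat flow estimates}\label{s:prelim}

\subsection{Weights and norms}
For $x_0\in\R^n$ and $R>0$ we set
\[
\eta(x)=\eta_{x_0,R}(x):=\exp\Big(-\sqrt{1+|x-x_0|^2/R^2}\Big).
\]
Then
\begin{equation}\label{eq:eta}
|\nabla\eta|\leq R^{-1}\eta,\qquad|\Delta\eta|\aleq R^{-2}\eta,\qquad\eta(x+z)\leq e^{|z|/R}\eta(x).
\end{equation}
We write $\|f\|_\eta:=\int_{\R^n}\eta|f|$ for a function, and $\|\mu\|_\eta:=\int_{\R^n}\eta\,d|\mu|$ for a measure. The last inequality in \eqref{eq:eta} and the Gaussian decay of the heat kernel give, for functions and for measures,
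\begin{equation}\label{eq:heat}
\|\nabla^ke^{t\Delta}f\|_\eta\aleq t^{-k/2}\|f\|_\eta\qquad\text{for }0<t\leq R^2,\quad k=0,1,2.
\end{equation}
We extend $A$ to a smooth, compactly supported field of symmetric bilinear maps on $\R^N$.

\subsection{Interior estimates}
The next lemma is the scaled form of standard consequences of the interior $L^q$- and Schauder estimates for the heat equation, see \cite[Chapter IV]{LSU}.

\begin{lemma}\label{la:interior}
\begin{enumerate}
\item If $V$ is smooth and $|\partial_tV-\Delta V|\leq r^{-1}|\nabla V|+r^{-2}|V|$ in $P_r(x,t)$, then
\[
|V(x,t)|+r|\nabla V(x,t)|\aleq\fint_{P_r(x,t)}|V|.
\]
\item If $U$ solves \eqref{eq:flow} in $P_r(x,t)$ and $|\nabla U|\leq\Lambda$ there, with $\Lambda r\leq2$, then $U$ is smooth and $|\nabla^kU|\leq C_k\Lambda r^{1-k}$ in $P_{r/2}(x,t)$ for all $k\geq1$.
\end{enumerate}
\end{lemma}

For solutions that are already known to be smooth, the usual point-selection argument converts a BMO bound into a gradient bound.

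\begin{lemma}\label{la:gradient}
Let $u$ be a smooth solution of \eqref{eq:flow} in $P_r(x,t)$ with $[u(s)]_{BMO(B(x,r))}\leq\eps$ for all $s$. If $\eps$ is small enough, depending on $n$ and $\Nr$, then $r|\nabla u(x,t)|\aleq\eps$.
\end{lemma}

\begin{proof}
On the closure of $P_{r/2}(x,t)$ set
\[
d(y,s):=\min\big\{\tfrac r2-|y-x|,\ (s-t+\tfrac{r^2}4)^{1/2}\big\}.
\]
Let $S$ be the maximum of $d|\nabla u|$, attained at $(y,s)$. We may assume $S>0$. Put $\Lambda:=|\nabla u(y,s)|$ and $\ell:=\min\{d(y,s)/2,1/\Lambda\}$. Then $|\nabla u|\leq2\Lambda$ in $P_\ell(y,s)$, so $|\nabla^2u(\cdot,s)|\aleq\Lambda/\ell$ in $B(y,\ell/2)$ by Lemma~\ref{la:interior}. By Taylor's formula, for a small fixed $c>0$ the mean oscillation of $u(s)$ on $B(y,c\ell)$ is at least a fixed multiple of $\Lambda\ell$. Hence $\min\{S/2,1\}=\Lambda\ell\aleq\eps$. For small $\eps$ this gives $S\aleq\eps$.
\end{proof}

\subsection{The heat flow with initial data in BMO}
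The following is essentially the existence theorem of \cite{W11}, which builds on \cite{KT01,KL12}. We include the proof because we need the initial data to be attained strongly in $W^{1,2}$.

\begin{proposition}\label{pr:existence}
There is $\eps_1=\eps_1(n,\Nr)>0$ such that the following holds. Let $u\in W^{1,2}_{loc}(\R^n,\Nr)$ be periodic, with $\eps:=[u]_{BMO(\R^n)}\leq\eps_1$. Then there is a smooth periodic solution $U:\R^n\times(0,\infty)\to\Nr$ of \eqref{eq:flow} such that $U(t)\to u$ in $W^{1,2}(\T^n)$ as $t\to0$, and
\begin{equation}\label{eq:decay}
\sqrt t\,|\nabla U|+t|\nabla^2U|+t|\partial_tU|\aleq\eps.
\end{equation}
\end{proposition}

\begin{proof}
Assume first that $u$ is smooth. By \cite{ES64} there is a smooth $\Nr$-valued solution $U$, which exists as long as its gradient stays bounded. Set
\[
X(T):=\sup_{t\leq T}\sqrt t\,\|\nabla U(t)\|_{L^\infty}+\sup_{x\in\R^n,\ r^2\leq T}\Big(r^{-n}\int_0^{r^2}\!\!\int_{B(x,r)}|\nabla U|^2\Big)^{\frac12}.
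\]
The corresponding quantity for $e^{t\Delta}u$ is $\aleq\eps$, by the Carleson measure characterization of BMO \cite[Chapter IV]{St93}. Write
\[
z(t):=U(t)-e^{t\Delta}u=\int_0^te^{(t-s)\Delta}F(s)\,ds,\qquad F:=A(U)(\nabla U,\nabla U).
\]
Let $t\leq T$. For $s>t/2$ we use $|F|\aleq X(T)^2/t$. For $s<t/2$ we cover $\R^n$ by balls of radius $\sqrt t$, and combine the Gaussian decay with $\int_0^t\int_{B(y,\sqrt t)}|F|\aleq X(T)^2t^{n/2}$. This gives
\[
|z|+\sqrt t\,|\nabla z|\aleq X(T)^2.
\]
Testing $\partial_tz-\Delta z=F$ with $\zeta^2z$, where $\zeta$ is a cutoff function for $B(x,r)\subset B(x,2r)$, we find for $r^2\leq T$
\[
r^{-n}\int_0^{r^2}\!\!\int_{B(x,r)}|\nabla z|^2\aleq\|z\|_{L^\infty}^2+\|z\|_{L^\infty}\,r^{-n}\int_0^{r^2}\!\!\int_{B(x,2r)}|F|\aleq X(T)^4.
\]
Thus $X(T)\aleq\eps+X(T)^2$. The function $X$ is continuous and tends to $0$ as $T\to0$. So $X(T)\aleq\eps$ for all $T$, provided $\eps$ is small. Hence $U$ is global, and \eqref{eq:decay} follows from Lemma~\ref{la:interior}.

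For general $u$, let $u_j:=\Pi(u*\varphi_{1/j})$, where $\varphi_{1/j}$ is a standard mollifier and $\Pi$ is the nearest point projection onto $\Nr$. This is well defined because $\operatorname{dist}(u*\varphi_{1/j},\Nr)\aleq\eps$. We have $[u_j]_{BMO(\R^n)}\aleq\eps$, and $u_j\to u$ in $W^{1,2}(\T^n)$. By Lemma~\ref{la:interior}, a subsequence of the corresponding flows converges locally smoothly for $t>0$ to a solution $U$ satisfying \eqref{eq:decay}. The energy identity of the smooth flows gives, in the limit,
\[
\|U(t)-u\|^2_{L^2(\T^n)}\leq\tfrac t2\|\nabla u\|^2_{L^2(\T^n)},\qquad\|\nabla U(t)\|_{L^2(\T^n)}\leq\|\nabla u\|_{L^2(\T^n)}.
\]
These two inequalities imply $U(t)\to u$ strongly in $W^{1,2}(\T^n)$.
\end{proof}

Differentiating \eqref{eq:flow}, we see that each of the $\R^N$-valued functions $V=\partial_tU$ and $V=\partial_jU$ solves
\begin{equation}\label{eq:linearized}
\partial_tV-\Delta V=b_k\partial_kV+cV,\qquad\sqrt t\,|b|+t|\nabla b|+t|c|\aleq\eps.
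\end{equation}
Here $b_k\xi=2A(U)(\partial_kU,\xi)$ and $c\xi=(dA(U)\xi)(\nabla U,\nabla U)$. After decreasing $\eps_1$, Lemma~\ref{la:interior}(1) applies with $r=\sqrt{t/2}$ and yields
\begin{equation}\label{eq:meanvalue}
|V(x,t)|+\sqrt t\,|\nabla V(x,t)|\aleq t^{-\frac n2}\sup_{t/2\leq s\leq t}\int_{B(x,\sqrt t)}|V(s)|.
\end{equation}

\section{Choice of extension: Theorem~\ref{th:periodic} implies Theorem~\ref{th:potential}}\label{s:extension}
We localize by even reflection. It preserves the constraint $u\in\Nr$ and the smallness in BMO, and it changes the tension field only by a measure.

\begin{lemma}\label{la:reflection}
Let $u\in W^{1,2}(B(0,1),\Nr)$, and assume that $\tau(u)=\mu$ is a finite measure. Set
\[
\Lambda:=|\mu|(B(0,1))+\|\nabla u\|_{L^1(B(0,1))},\qquad c_0:=\frac1{8\sqrt n}.
\]
There are $\ell\in(c_0,2c_0)$ and a map $\tilde u\in W^{1,2}_{loc}(\R^n,\Nr)$ of period $4\ell$ such that $\tilde u=u$ in $B(0,c_0)$, the tension field $\tilde\mu:=\tau(\tilde u)$ is a measure, and
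\[
[\tilde u]_{BMO(\R^n)}\aleq[u]_{BMO(B(0,1))},\qquad|\tilde\mu|(\T^n)+\|\nabla\tilde u\|_{L^1(\T^n)}\aleq\Lambda.
\]
\end{lemma}

\begin{proof}
Let $\mathcal C:=[-\ell,\ell]^n$, and note that $\Delta u$ is a finite measure. By mollification and Fubini's theorem, for a.e.\ $\ell\in(c_0,2c_0)$ we have $|\Delta u|(\partial\mathcal C)=0$ and
\begin{equation}\label{eq:green}
\int_{\mathcal C}\nabla u\cdot\nabla\varphi=\int_{\partial\mathcal C}\varphi\,\partial_\nu u-\int_{\mathcal C}\varphi\,d(\Delta u)\qquad\text{for all }\varphi\in C^\infty(\R^n).
\end{equation}
We choose such an $\ell$ for which also $\int_{\partial\mathcal C}|\nabla u|\aleq\Lambda$.

Let $\pi:\R^n\to\mathcal C$ be the folding map given by repeated reflection in the faces of $\mathcal C$, and set $\tilde u:=u\circ\pi$. We sum \eqref{eq:green} over the reflected cubes. Since the quadratic term is invariant under reflections, $\tau(\tilde u)$ consists of the reflected copies of the restriction of $\mu$ to $\mathcal C$, and of a measure on the faces with density $-2\partial_\nu u$. This proves the second estimate.

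If $r\leq\ell$, then $\pi$ maps $B(y,r)$ into $B(\pi(y),r)\subset B(0,1)$, piecewise isometrically and with multiplicity at most $2^n$. If $r>\ell$, then $\fint_{B(y,r)}|\tilde u-a|\aleq\fint_{B(0,1/4)}|u-a|$ for every $a\in\R^N$. This proves the first estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:potential}, assuming Theorem~\ref{th:periodic}]
By scaling and covering it suffices to treat $B=B(0,1)$ and a.e.\ $x\in B(0,c_0/2)$. Let $\tilde u$, $\tilde\mu$ and $\Lambda$ be as in Lemma~\ref{la:reflection}. For small $\eps_0$, Theorem~\ref{th:periodic} applies to $\tilde u$. Let $U$ be its flow, and set
\[
H(x,\sigma):=\sigma^{-\frac n2}\int_{\R^n}e^{-|x-y|/\sqrt\sigma}\,d|\tilde\mu|(y).
\]
We have $\nabla U(t_j)\to\nabla\tilde u$ a.e.\ along a sequence $t_j\to0$. Integrating the bound for $\nabla\partial_tU$ in time, we get for a.e.\ $x\in\R^n$ and all $t>0$
\begin{equation}\label{eq:telescope}
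|\nabla\tilde u(x)-\nabla U(x,t)|\aleq\int_0^tH(x,\sigma)\,\frac{d\sigma}{\sqrt\sigma}.
\end{equation}
If $|x|<c_0/2$, then $|\tilde\mu|(B(x,s)\setminus B(0,c_0))\aleq\Lambda s^n$ for all $s>0$. Therefore
\begin{equation}\label{eq:H}
H(x,\sigma)\aleq\Lambda+\sigma^{-\frac n2}\int_Be^{-|x-y|/\sqrt\sigma}\,d|\mu|(y)\aleq\Lambda+\Mx\mu(x).
\end{equation}
By \eqref{eq:decay}, \eqref{eq:telescope} and \eqref{eq:H},
\[
|\nabla u(x)|\aleq\frac{[u]_{BMO(B)}}{\sqrt t}+\sqrt t\,\big(\Lambda+\Mx\mu(x)\big)\qquad\text{for all }t>0.
\]
We optimize in $t$, as in Hedberg's inequality \cite{He72}. Since $|\mu|(B)\aleq\Mx\mu(x)$, this gives \eqref{eq:maximal}.

Next we integrate \eqref{eq:telescope} over $\T^n$. As $\int_{\T^n}H(\cdot,\sigma)\aleq|\tilde\mu|(\T^n)$, we obtain $\|\nabla U(t)\|_{L^1(\T^n)}\aleq\Lambda$ for $t\leq1$. Then \eqref{eq:meanvalue}, applied to $V=\partial_jU$, gives $|\nabla U(x,1)|\aleq\Lambda$. Now use \eqref{eq:telescope} with $t=1$, the first inequality in \eqref{eq:H}, and
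\[
\int_0^\infty\sigma^{-\frac{n+1}2}e^{-|x-y|/\sqrt\sigma}\,d\sigma=C(n)\,|x-y|^{1-n}.
\]
We find $|\nabla u(x)|\aleq\Lambda+\int_B|x-y|^{1-n}d|\mu|(y)$. The last integral also controls $|\mu|(B)$, and \eqref{eq:riesz} follows.
\end{proof}

\section{$L^1$-estimates for the tension field: Proof of Proposition~\ref{pr:L1intro}}\label{s:L1}
In this section $U:\R^n\times(0,T]\to\Nr$ is a smooth periodic solution of \eqref{eq:flow} that satisfies \eqref{eq:kappa}, and $V:=\partial_tU$. Along with Proposition~\ref{pr:L1intro} we prove its weighted version.

\begin{proposition}\label{pr:L1}
Let $\eta=\eta_{x_0,R}$. Then $\|V(t)\|_\eta\aleq\|V(s)\|_\eta$ whenever $0<s<t\leq\min\{T,R^2\}$.
\end{proposition}

To avoid the zeros of $V$, we work in the bundle $U^*T\Nr\oplus\R$. Let $D$ be the sum of the pulled back Levi-Civita connection and the trivial connection. We extend $\Rm$ by zero in the additional direction. It keeps its symmetries and its bound $K$, and with the usual sign convention $D_aD_b-D_bD_a=\Rm(\partial_aU,\partial_bU)$.

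Fix $\delta\in(0,\kappa/T]$, and set $U_k:=(\partial_kU,0)$ and $W:=(V,\delta)$. The flow equation reads $D_kU_k=(V,0)$. Moreover $D_jU_k=D_kU_j$, and $DW=D(V,0)$. Commuting derivatives, we get
\begin{equation}\label{eq:structure}
\begin{aligned}
D_tU_k&=D_kW,\\
D_tW&=D_jD_jW+\Rm(W,U_k)U_k,\\
D_jD_jU_k&=D_kW+\Rm(U_j,U_k)U_j.
\end{aligned}
\end{equation}
We write $W$ in polar form and split $U_k$ accordingly:
\[
W=\rho\psi,\quad|\psi|=1,\qquad U_k=\beta_k\psi+\alpha_k,\quad\alpha_k\perp\psi.
\]
All these quantities are smooth, since $\rho\geq\delta$. We also set
\[
Q:=\sum_k|\alpha_k|^2,\qquad Z:=\beta_k\alpha_k,\qquad S:=\Rm(\psi,U_k)U_k=\Rm(\psi,\alpha_k)U_k.
\]
For the second derivatives we write
\[
D_jU_k=h_{jk}\psi+G_{jk},\quad G_{jk}\perp\psi,\qquad X_j:=\scal{\alpha_k}{G_{jk}},\qquad\gamma_{jk}:=\scal{D_j\psi}{\alpha_k}.
\]
Finally, $|D\psi|^2:=\sum_j|D_j\psi|^2$ involves only spatial derivatives.

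\begin{lemma}\label{la:identities}
We have
\begin{equation}\label{eq:rho}
(\partial_t-\Delta)\rho=-\rho|D\psi|^2+\rho\scal S\psi,
\end{equation}
and
\begin{equation}\label{eq:rhoQ}
\begin{aligned}
(\partial_t-\Delta)(\rho Q)+4\di(\rho X)={}&2\rho|G|^2+2\rho|\gamma|^2-\rho\big(2|\beta|^2+Q\big)|D\psi|^2+4\rho^2\scal{\alpha_k}{D_k\psi}\\
&+\rho\Big(Q\scal S\psi+2\scal{\alpha_k}{\Rm(U_j,U_k)U_j}-2\scal ZS\Big).
\end{aligned}
\end{equation}
\end{lemma}

It is essential that $\nabla\rho$ does not occur on the right-hand side of \eqref{eq:rhoQ}, because we have no control of $|\nabla\rho|/\rho$.

\begin{proof}
The second equation in \eqref{eq:structure} says
\[
\partial_t\rho\,\psi+\rho D_t\psi=\Delta\rho\,\psi+2\partial_j\rho\,D_j\psi+\rho D_jD_j\psi+\rho S.
\]
Its scalar product with $\psi$ is \eqref{eq:rho}. With $Y_j:=\scal Z{D_j\psi}$, its scalar product with $Z$ is
\begin{equation}\label{eq:Zpsi}
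\rho\scal Z{D_t\psi}=2\nabla\rho\cdot Y+\rho\scal Z{D_jD_j\psi}+\rho\scal ZS.
\end{equation}
Since $Q=|\nabla U|^2-|\beta|^2$, for every space or time derivative $\partial_a$ we have
\[
\tfrac12\partial_aQ=\scal{\alpha_k}{D_aU_k}-\scal Z{D_a\psi}.
\]
Thus $\nabla Q=2X-2Y$. Using $\scal{\alpha_k}{D_kW}=\rho\scal{\alpha_k}{D_k\psi}$, \eqref{eq:structure} and \eqref{eq:Zpsi}, we also get
\begin{equation}\label{eq:timepart}
\rho\,\partial_tQ=2\rho^2\scal{\alpha_k}{D_k\psi}-4\nabla\rho\cdot Y-2\rho\scal Z{D_jD_j\psi}-2\rho\scal ZS.
\end{equation}
From $\nabla Q=2X-2Y$ we obtain
\begin{equation}\label{eq:spacepart}
-\rho\Delta Q-2\nabla\rho\cdot\nabla Q=-4\di(\rho X)+2\rho\di X+2\rho\di Y+4\nabla\rho\cdot Y.
\end{equation}

It remains to compute the two divergences. We have
\[
\partial_j\beta_k=h_{jk}+\gamma_{jk},\qquad D_j\alpha_k=G_{jk}-\gamma_{jk}\psi-\beta_kD_j\psi.
\]
As $X_j=\scal{\alpha_k}{D_jU_k}$, the third equation in \eqref{eq:structure} gives
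\[
\di X=|G|^2-\gamma_{jk}h_{jk}-\beta_k\scal{D_j\psi}{G_{jk}}+\rho\scal{\alpha_k}{D_k\psi}+\scal{\alpha_k}{\Rm(U_j,U_k)U_j}.
\]
From $D_jZ=(h_{jk}+\gamma_{jk})\alpha_k+\beta_kD_j\alpha_k$ we get
\[
\di Y=\gamma_{jk}h_{jk}+|\gamma|^2+\beta_k\scal{G_{jk}}{D_j\psi}-|\beta|^2|D\psi|^2+\scal Z{D_jD_j\psi}.
\]
We insert both formulas into \eqref{eq:spacepart} and add \eqref{eq:timepart}. The terms containing $\nabla\rho\cdot Y$, $\scal Z{D_jD_j\psi}$, $\gamma_{jk}h_{jk}$ and $\beta_k\scal{G_{jk}}{D_j\psi}$ cancel. Adding $Q$ times \eqref{eq:rho} yields \eqref{eq:rhoQ}.
\end{proof}

The regularized form of the density \eqref{eq:density} is
\[
\Phi:=\rho\,(1-2KtQ).
\]
By \eqref{eq:kappa} we have $2KtQ\leq\frac1{11}$, and hence $\frac{10}{11}\rho\leq\Phi\leq\rho$.

\begin{lemma}[Monotonicity formula]\label{la:monotone}
We have
\[
(\partial_t-\Delta)\Phi\leq8Kt\di(\rho X)-4Kt\,\rho|G|^2.
\]
\end{lemma}

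\begin{proof}
Each curvature term is quadratic in $\alpha$. Indeed, by the symmetries of $\Rm$,
\[
\scal S\psi=\scal{\Rm(\psi,\alpha_k)\alpha_k}\psi,\qquad\Rm(U_j,U_k)=\Rm(\alpha_j,U_k)+\beta_j\Rm(\psi,\alpha_k).
\]
Moreover $|S|\leq K\sqrt Q\,|\nabla U|$ and $|Z|\leq\sqrt Q\,|\nabla U|$. Therefore
\[
|\scal S\psi|\leq KQ,\qquad|\scal{\alpha_k}{\Rm(U_j,U_k)U_j}|\leq2KQ|\nabla U|^2,\qquad|\scal ZS|\leq KQ|\nabla U|^2.
\]
So the second line of \eqref{eq:rhoQ} is at least $-7K\rho Q|\nabla U|^2$. We also have
\[
2|\beta|^2+Q\leq2|\nabla U|^2,\qquad2|\scal{\alpha_k}{D_k\psi}|\leq Q+|D\psi|^2,\qquad t|\nabla U|^2\leq\kappa,\qquad t\rho\leq2\kappa.
\]
Since $K\geq1$, identity \eqref{eq:rhoQ} implies
\[
t(\partial_t-\Delta)(\rho Q)\geq-4t\di(\rho X)+2t\rho|G|^2-6\kappa\rho|D\psi|^2-11K\kappa\rho Q.
\]
Together with \eqref{eq:rho} this gives
\begin{align*}
(\partial_t-\Delta)\Phi&=(\partial_t-\Delta)\rho-2K\rho Q-2Kt(\partial_t-\Delta)(\rho Q)\\
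&\leq8Kt\di(\rho X)-4Kt\rho|G|^2-(1-12K\kappa)\rho|D\psi|^2-K(1-22K\kappa)\rho Q.
\end{align*}
The last two terms are nonpositive by the choice of $\kappa$.
\end{proof}

\begin{proof}[Proof of Propositions~\ref{pr:L1intro} and~\ref{pr:L1}]
By Lemma~\ref{la:monotone}, $\int_{\T^n}\Phi$ is nonincreasing. Since $\frac{10}{11}\rho\leq\Phi\leq\rho$, and $\rho\to|V|$ uniformly as $\delta\to0$, Proposition~\ref{pr:L1intro} follows.

For the weighted estimate we multiply by $\eta$ and integrate by parts on $\R^n$. This is allowed because $\eta$ decays exponentially and all other functions are smooth and periodic. Using $|X|\leq\sqrt Q\,|G|$, Young's inequality and \eqref{eq:eta}, we find
\begin{align*}
\frac d{dt}\int\eta\Phi&\leq\int\Phi\Delta\eta+8Kt\int\rho|\nabla\eta|\sqrt Q\,|G|-4Kt\int\eta\rho|G|^2\\
&\leq\int\Phi\Delta\eta+\int4KtQ\,\rho\,\frac{|\nabla\eta|^2}\eta\ \leq\ \frac{C(n)}{R^2}\int\eta\Phi.
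\end{align*}
We apply Gr\"onwall's inequality on $[s,t]\subset(0,R^2]$ and let $\delta\to0$.
\end{proof}

\section{Estimates at the initial time: Proof of Theorem~\ref{th:periodic}}\label{s:initial}
Let $u$, $\mu$ and $U$ be as in Theorem~\ref{th:periodic}. Set $\eps:=[u]_{BMO(\R^n)}$ and $V:=\partial_tU$. The equation $\tau(u)=\mu$ enters only through the next lemma.

\begin{lemma}\label{la:initial}
If $\eps_2$ is small enough, then for every weight $\eta=\eta_{x_0,R}$
\[
\limsup_{t\to0}\|V(t)\|_\eta\aleq\|\mu\|_\eta.
\]
\end{lemma}

\begin{proof}
We only consider $t\leq R^2$, so that \eqref{eq:heat} is available. Set
\[
w(t):=U(t)-u,\qquad E(t):=A(U(t))(\nabla U(t),\nabla U(t))-A(u)(\nabla u,\nabla u).
\]
Then $\partial_tw-\Delta w=\mu+E$ and $w(0)=0$. Since $U(t)\to u$ strongly in $W^{1,2}(\T^n)$, we have $E(t)\to0$ in $L^1(\T^n)$. By periodicity, $\|E(t)\|_\eta\to0$. Duhamel's formula gives
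\begin{equation}\label{eq:w}
\sup_{s\leq t}\|w(s)\|_\eta\aleq t\,m(t),\qquad m(t):=\|\mu\|_\eta+\sup_{s\leq t}\|E(s)\|_\eta.
\end{equation}

We now pass from $w$ to $V=\partial_tw$. By \eqref{eq:linearized}, with $\tilde c:=c-\partial_kb_k$, we have for $0<s<t$
\[
V(t)=e^{(t-s)\Delta}\partial_sw(s)+\int_s^te^{(t-\sigma)\Delta}\big(\partial_k(b_kV)+\tilde cV\big)(\sigma)\,d\sigma.
\]
We average this identity over $s\in(t/4,t/2)$. After an integration by parts, the first term becomes
\[
\frac4t\Big[e^{(t-s)\Delta}w(s)\Big]_{s=t/4}^{s=t/2}+\frac4t\int_{t/4}^{t/2}\Delta e^{(t-s)\Delta}w(s)\,ds.
\]
By \eqref{eq:heat} and \eqref{eq:w}, its norm is $\aleq m(t)$. By \eqref{eq:heat} and \eqref{eq:linearized}, the norm of the second term is
\[
\aleq\eps\int_{t/4}^t\Big(\frac1{\sqrt{(t-\sigma)\sigma}}+\frac1\sigma\Big)\|V(\sigma)\|_\eta\,d\sigma.
\]
Hence there is $C_1=C_1(n,\Nr)$ such that
\begin{equation}\label{eq:absorb}
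\|V(t)\|_\eta\leq C_1m(t)+C_1\eps\sup_{t/4\leq\sigma\leq t}\|V(\sigma)\|_\eta.
\end{equation}
Fix $t_0\leq R^2$ and $h>0$, and set
\[
\Gamma_h:=\sup_{0<t\leq t_0}\frac t{t+h}\|V(t)\|_\eta.
\]
This is finite by \eqref{eq:decay}. For $\sigma\in[t/4,t]$ we have $\frac t{t+h}\leq\frac{4\sigma}{\sigma+h}$, so \eqref{eq:absorb} gives $\Gamma_h\leq C_1m(t_0)+4C_1\eps\Gamma_h$. If $8C_1\eps_2\leq1$, we conclude that $\Gamma_h\leq2C_1m(t_0)$. We let first $h\to0$ and then $t_0\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:periodic}]
We choose $\eps_2\leq\eps_1$ so small that Lemma~\ref{la:initial} holds and \eqref{eq:decay} implies \eqref{eq:kappa}. Fix $(x,t)$, and take $\eta=\eta_{x,\sqrt t}$. By Proposition~\ref{pr:L1} and Lemma~\ref{la:initial},
\[
\sup_{0<s\leq t}\|V(s)\|_\eta\aleq\|\mu\|_\eta\leq\int_{\R^n}e^{-|x-y|/\sqrt t}\,d|\mu|(y).
\]
Since $\eta\geq e^{-\sqrt2}$ on $B(x,\sqrt t)$, the claim follows from \eqref{eq:meanvalue}.
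\end{proof}

By Section~\ref{s:extension}, Theorem~\ref{th:potential} is now proved as well.

\section{Applications to harmonic maps: Proof of Theorem~\ref{th:main} and Corollary~\ref{co:CZ}}\label{s:harmonic}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We apply \eqref{eq:riesz} with $\mu=0$ on balls contained in $B$. This shows that $\nabla u$ is locally bounded. We may view $u$ as a solution of \eqref{eq:flow} that does not depend on time. It is smooth by Lemma~\ref{la:interior}(2). The gradient estimate follows from Lemma~\ref{la:gradient}, applied on $B(x,r/2)$ for $x\in B(x_0,r/2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:CZ}]
The kernel $|x|^{1-n}$ belongs to $L^{(\frac n{n-1},\infty)}(\R^n)$, so (1) follows from \eqref{eq:riesz}.

For (2), estimate \eqref{eq:maximal} and the maximal theorem give
\[
\big\||\nabla u|^2\big\|_{L^q(B(0,1/2))}\leq C_q\big(\|\tau(u)\|_{L^q(B)}+\|\nabla u\|_{L^1(B)}\big).
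\]
Since $|\Delta u|\aleq|\tau(u)|+|\nabla u|^2$, the same bound holds for $\Delta u$. The linear interior $W^{2,q}$-estimate, applied to $u-(u)_B$, yields the inequality. The same argument works on every ball contained in $B$, so $u\in W^{2,q}_{loc}(B)$.

For (3), estimate \eqref{eq:riesz} and H\"older's inequality in Lorentz spaces show that $\nabla u$ is locally bounded. Thus $\Delta u\in L^{(n,1)}_{loc}(B)$, and $\nabla u$ is continuous by Stein's theorem \cite{St81}.
\end{proof}

\section{Applications to the heat flow: Proof of Theorem~\ref{th:flow}}\label{s:flow}

\begin{proof}[Proof of (1)]
Set $F:=A(u)(\nabla u,\nabla u)$. For a cylinder $P_r=P_r(x,t)\subset B\times(0,T)$ let
\[
\Psi(r):=\fint_{P_r}\big(|\nabla u|^2+r^2|\partial_tu|^2\big).
\]
For a.e.\ $s$ we have $\tau(u(s))=\partial_tu(s)\in L^2(B)$. We apply \eqref{eq:maximal} to $u(s)$ on $B(x,r)$, take squares, use the maximal theorem in $L^2$, and integrate in $s$. The result is
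\begin{equation}\label{eq:F}
r^2\fint_{P_{r/2}}|F|^2\aleq\eps_0^2\,\Psi(r).
\end{equation}
Let $z$ solve $\partial_tz-\Delta z=F\mathbf 1_{P_{r/2}}$ in $\R^n\times(t-r^2/4,t)$ with zero initial data. The energy identity and \eqref{eq:F} give
\[
\fint_{P_{r/2}}\big(|\nabla z|^2+r^2|\partial_tz|^2\big)\aleq\eps_0^2\,\Psi(r).
\]
The function $h:=u-z$ is caloric in $P_{r/2}$, so $|\nabla h|^2+r^2|\partial_th|^2\aleq\Psi(r)$ in $P_{r/4}$. Hence
\[
\Psi(\theta r)\leq C_2\big(1+\eps_0^2\theta^{-n-2}\big)\Psi(r)\qquad\text{for }\theta\leq\tfrac14.
\]
We fix $\theta$ with $2C_2\leq\theta^{-1/2}$, and require $\eps_0^2\leq\theta^{n+2}$. Then $\Psi(\theta r)\leq\theta^{-1/2}\Psi(r)$. By iteration,
\begin{equation}\label{eq:morreyF}
\fint_{P_r(x,t)}|F|\aleq\Psi(r)\leq C'r^{-1/2}
\end{equation}
for small $r$, where $C'$ depends on $u$ and is locally uniform in $(x,t)$.

Let $P$ be a cylinder compactly contained in $B\times(0,T)$. In $P$, the map $u$ is the sum of a caloric function and of the heat potential of $F\mathbf 1_P$. The gradient of the heat kernel is $\aleq(|x|+\sqrt t)^{-n-1}$. By \eqref{eq:morreyF}, the dyadic scale $r$ therefore contributes at most a constant times $r^{1/2}$ to the gradient of the potential. Thus $\nabla u$ is locally bounded, and $u$ is smooth by Lemma~\ref{la:interior}(2).
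\end{proof}

\begin{proof}[Proof of (2)]
Let $u$ and $v$ be two such solutions. They are smooth for $t>0$ by (1), and Lemma~\ref{la:gradient} gives
\[
|\nabla u|+|\nabla v|\aleq a(t):=\frac{\eps_0}{\min\{\sqrt t,r_0\}}.
\]
From here on the argument is standard, cf.\ \cite{HW16}. The difference $w:=u-v$ satisfies $|\partial_tw-\Delta w|\aleq a|\nabla w|+a^2|w|$. Testing with $w$, we get for small $\eps_0$
\[
\frac d{dt}\|w\|_{L^2(M)}^2\leq Ca^2\|w\|^2_{L^2(M)}\leq\frac1{2\min\{t,r_0^2\}}\|w\|_{L^2(M)}^2.
\]
So $t^{-1/2}\|w(t)\|_{L^2(M)}^2$ is nonincreasing for $t<r_0^2$. It tends to $0$ as $t\to0$, because
\[
\|w(t)\|_{L^2(M)}^2\leq t\,\|\partial_tw\|^2_{L^2(M\times(0,T))}.
\]
Hence $w=0$ for small times, and then for all times by Gr\"onwall's inequality.
\end{proof}

\section{Antisymmetric potentials: Proof of Theorem~\ref{th:example}}\label{s:example}
As in the example of \cite{MS26} for the $n$-Laplacian, our map winds infinitely often around a circle, and a small transversal component makes room for an antisymmetric potential. To have both finite energy and small mean oscillation, we spread the singularity over a Cantor set of dimension slightly less than $n-2$. It suffices to treat $n=3$, since we can add variables on which $u$ does not depend. All constants in this section are absolute.

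\subsection{The phase}
Let $\eps>0$ be small, and set $\delta:=\eps^2$ and $\lambda:=(1-\delta)/2$. Let $\Sigma\subset[0,1]\times\{0\}\times\{0\}$ be the symmetric Cantor set whose $k$-th generation consists of $2^k$ intervals $I$ of length $|I|=\lambda^k$. For each $I$, let $x_I$ be the midpoint of $I$ shifted by $|I|e_3$. Put $r_I:=|I|/20$ and $B_I:=B(x_I,r_I)$. The doubled balls $2B_I$ are pairwise disjoint, and they accumulate only at $\Sigma$. Define
\[
\nu:=\sum_I\eps\delta|I|\,\frac{\mathbf 1_{B_I}}{|B_I|},\qquad\phi(x):=\int\frac{\nu(y)\,dy}{4\pi|x-y|}=\frac1{4\pi}\int_0^\infty\frac{\nu(B(x,r))}{r^2}\,dr.
\]
Then $-\Delta\phi=\nu$, and $\phi$ is continuous in $\R^3\setminus\Sigma$.

\begin{lemma}\label{la:phase}
We have $\phi\in W^{1,2}_{loc}(\R^3)$ and $[\phi]_{BMO(\R^3)}\aleq\eps$. The function $\phi$ is unbounded near every point of $\Sigma$. If $\eps$ is small, then $|\nabla\phi|\gtrsim\eps/|I|$ in $2B_I$ for every $I$.
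\end{lemma}

\begin{proof}
The balls belonging to $I$ and to all its descendants carry the mass
\begin{equation}\label{eq:mass}
\eps\delta|I|\sum_{j\geq0}(2\lambda)^j=\eps|I|.
\end{equation}
We claim that $\nu(B(x,r))\aleq\eps r$ for every ball. The intervals with $|I|\leq r$ for which $B_I$ meets $B(x,r)$ are contained in boundedly many intervals of the construction of length at most $r$. To these we apply \eqref{eq:mass}. Boundedly many balls $B_I$ with $|I|>r$ meet $B(x,r)$, and on them $\nu\aleq\eps r^{-2}$. This proves the claim. It follows that
\[
\int_{B(x,r)}|\nabla\phi|\aleq r\,\nu(B(x,2r))+r^3\int_{|y-x|>2r}\frac{\nu(y)\,dy}{|x-y|^2}\aleq\eps r^2,
\]
and the Poincar\'e inequality gives the BMO bound.

Let $x\in B_I$, with $I$ of generation $k$. Applying \eqref{eq:mass} to the ancestors of $I$, we get $\nu(B(x,2r))\gtrsim\eps r$ for $|I|\leq r\leq1$. We also have $\nu(B(x,r))\aleq\eps r^3/|I|^2$ for $r\leq r_I$, and $\nu(\R^3)=\eps$. Together with the claim this yields
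\[
\eps k\aleq\phi(x)\aleq\eps(k+1).
\]
So $\phi$ is unbounded near every point of $\Sigma$. Approximating $\nu$ by finitely many generations, we also find
\[
\int_{\R^3}|\nabla\phi|^2\leq\int_{\R^3}\phi\,\nu\aleq\eps^2\delta\sum_k(k+1)(1-\delta)^k<\infty.
\]

Finally, let $x\in2B_I$, and consider
\[
-\partial_3\phi(x)=\int\frac{x_3-y_3}{4\pi|x-y|^3}\,\nu(y)\,dy.
\]
We have $x_3\geq0.9|I|$, while $y_3\leq0.6|I|$ on the balls of all generations after the $k$-th. These generations therefore contribute nonnegatively, and the descendants of $I$ alone contribute $\gtrsim\eps/|I|$. The centres $x_J$ of a generation $j\leq k$ lie on a line, at mutual distance at least $\lambda^j$. The absolute value of the contribution of that generation is thus
\[
\aleq\sum_J\frac{\eps\delta\lambda^j}{(\lambda^j+|x-x_J|)^2}\aleq\eps\delta\lambda^{-j}.
\]
The sum over $j\leq k$ is $\aleq\eps\delta/|I|$, which can be absorbed when $\delta$ is small.
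\end{proof}

\subsection{The transversal component and the potential}
Let $\chi(y):=(4-|y|^2)_+^3$ and $\zeta(y):=\chi(y)\,y$. Then $\zeta\in C^2(\R^3,\R^3)$ and $|\nabla\zeta||\Delta\zeta|\aleq\chi$. Set
\[
g(x):=\delta\sum_I\zeta\Big(\frac{x-x_I}{r_I}\Big).
\]
Since $\sum_I|I|<\infty$, we have $g\in W^{1,2}(\R^3,\R^3)$ and $\Delta g\in L^1(\R^3,\R^3)$. Moreover $|g|\aleq\delta$.

\begin{lemma}\label{la:omega}
There are measurable vector fields $\omega_1,\omega_2,\omega_3$ with $|\omega_j|\aleq|\nabla\phi|$ such that, almost everywhere,
\[
-\Delta\phi=\omega_j\cdot\nabla g^j,\qquad\Delta g^j=\omega_j\cdot\nabla\phi.
\]
\end{lemma}

\begin{proof}
Outside the balls $2B_I$ we take $\omega_j=0$. For $x\in2B_I$, write $\chi=\chi((x-x_I)/r_I)$, and choose measurably a unit vector $e=(e^1,e^2,e^3)$ that is orthogonal to $\nabla\phi(x)$ and to $x-x_I$. Then $\partial_eg=\delta\chi e/r_I$. Define
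\[
\omega_j:=\frac{\Delta g^j}{|\nabla\phi|^2}\nabla\phi+\xi\,e^je,\qquad\xi:=\frac{r_I}{\delta\chi}\Big(\nu-\frac{\Delta g^i\,\nabla g^i\cdot\nabla\phi}{|\nabla\phi|^2}\Big).
\]
Both equations hold by construction. Since $\chi\geq1$ on $B_I$, we have $\nu\aleq\eps\delta\chi/|I|^2$ in $2B_I$. By Lemma~\ref{la:phase} and $\delta=\eps^2$,
\[
\frac{|\Delta g|}{|\nabla\phi|}\aleq\frac\eps{|I|},\qquad\frac{|\Delta g||\nabla g|}{|\nabla\phi|}\aleq\frac{\eps\delta\chi}{|I|^2}.
\]
Hence $|\omega_j|\aleq\eps/|I|\aleq|\nabla\phi|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:example}]
Set
\[
u:=(\cos\phi,\sin\phi,g)\in\R^2\times\R^3.
\]
Then $u\in W^{1,2}_{loc}\cap L^\infty$ and $[u]_{BMO(\R^3)}\aleq\eps$. For $x\in\Sigma$ and $r>0$ the set $B(x,r)\setminus\Sigma$ is connected, and $\phi$ is continuous and unbounded on it. So $(\cos\phi,\sin\phi)$ covers the whole circle there, and no representative of $u$ is continuous at $x$.

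Let $a:=(\cos\phi,\sin\phi,0)$ and $b:=(-\sin\phi,\cos\phi,0)$, and let $E_1,E_2,E_3$ be the standard basis of the factor $\R^3$. Since $\phi\in W^{1,2}_{loc}$ and $\Delta\phi\in L^1$, the chain rule gives, in the sense of distributions,
\[
-\Delta u=|\nabla\phi|^2a-\Delta\phi\,b-\Delta g^jE_j.
\]
By Lemma~\ref{la:omega}, the right-hand side equals $\Omega\cdot\nabla u$ for
\[
\Omega:=(a\otimes b-b\otimes a)\,\nabla\phi+(b\otimes E_j-E_j\otimes b)\,\omega_j.
\]
This potential is antisymmetric, and $|\Omega|\aleq|\nabla\phi|\leq|\nabla u|$.
\end{proof}

\end{document}
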